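\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm,enumerate}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}
\numberwithin{equation}{section}

\def\B#1{\mathbf{#1}}
\def\F#1{\mathfrak{#1}}
\def\ba{\bm{\alpha}}
\def\bg{\bm{\gamma}}
\def\bxi{\bm{\xi}}
\def\dd{\,\mathrm{d}}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Ad{\mathbb A_{\mathbb Q}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\sing}{Sing}
\DeclareMathOperator{\card}{Card}

\title{Manin's conjecture for zero loci in Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
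Let $X$ be a smooth subvariety of a product of Grassmannians over $\Q$, cut out by a section of a vector bundle built from the dual tautological bundles. We prove the Manin--Peyre conjecture for $X$, with equidistribution, whenever the underlying vector spaces have large dimension in terms of the bundle. This covers complete intersections in ordinary, orthogonal and symplectic Grassmannians, as well as complete intersections of arbitrary multidegrees in products of projective spaces. The proof rests on an asymptotic formula for systems of multihomogeneous forms in boxes whose sides are unrelated.
\end{abstract}

\maketitle

\section{Introduction}

A conjecture of Manin predicts that the density of rational points on a Fano variety is governed by its geometry. If $X$ is a smooth Fano variety over $\Q$ of Picard rank $\rho$ then, once an exceptional set has been discarded, the number of rational points of anticanonical height at most $B$ should be asymptotic to $cB(\log B)^{\rho-1}$, with a constant $c$ described by Peyre \cite{peyre}. Franke, Manin and Tschinkel \cite{FMT} supported the conjecture by two families of examples. One consists of flag varieties, which they treat by means of Eisenstein series; the case of Grassmannians goes back to Schmidt \cite{schmidt68}. The other consists of complete intersections of large dimension in projective space, where the result comes from Birch's theorem \cite{birch}.

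The second family has since been much enlarged. Browning and Heath-Brown \cite{BHB} handle all smooth complete intersections of large dimension in projective space, and Schindler \cite{schindler} and Mignot \cite{mignot} obtain results in biprojective space and in toric varieties. To our knowledge, however, the two families have not been brought together, and the conjecture has remained open even for smooth hypersurfaces of given degree in the Grassmannian of planes in $\Q^n$, however large $n$ may be.

In this paper we settle it for such hypersurfaces, and more generally for zero loci of homogeneous bundles of the following kind. Let
\[
 Y=\prod_{\nu=1}^{\rho}\Gr(k_\nu,n_\nu),\qquad M=\prod_{\nu=1}^{\rho}\Mat_{n_\nu\times k_\nu},\qquad G=\prod_{\nu=1}^{\rho}\GL_{k_\nu},
\]
and put $m=k_1+\dots+k_\rho$. Then $Y=M^\circ/G$, where $M^\circ$ consists of the tuples $x=(x_1,\dots,x_\rho)$ of matrices of full rank. Let $\pi:G\to\GL_r$ be a representation over $\Q$ without trivial summand, whose entries are polynomials of degree at most $D$. The associated bundle on $Y$ is a direct sum of tensor products of Schur functors of the dual tautological bundles, and its sections are the polynomial maps $\B f=(f_1,\dots,f_r)$ on $M$ with
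\[
 \B f(xg)=\B f(x)\pi(g)\qquad(g\in G).
\]
We call $\B f$ \emph{non-singular} if its Jacobian has rank $r$ at each of its complex zeros in $M^\circ$, so that its zero locus $X\subset Y$ is smooth of codimension $r$.

Write $\det\pi(g)=\prod_\nu(\det g_\nu)^{c_\nu}$ and $a_\nu=n_\nu-c_\nu$. For $x\in X(\Q)$ let $H_\nu(x)$ be the determinant of the lattice of integer points in the $\nu$-th subspace. Then $H=\prod_\nu H_\nu^{a_\nu}$ is an anticanonical height, and we denote by $\tau$ the corresponding Tamagawa measure on $X(\Ad)$.

\begin{thm}\label{thm:manin}
Let $X$ be the zero locus of a non-singular section defined over $\Q$, and assume that
\begin{equation}\label{cond}
 \min_\nu n_\nu\ge(6Dr)^{6Dm}.
\end{equation}
Then $X$ is a Fano variety of Picard rank $\rho$, and it has a dense open subset $U$ such that, as $B\to\infty$,
\[
 \card\{x\in U(\Q):H(x)\le B\}=\frac{\tau(X(\Ad))+o(1)}{(\rho-1)!\,a_1\cdots a_\rho}\,B(\log B)^{\rho-1}.
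\]
If $X(\Ad)\ne\emptyset$, then these points become equidistributed in $X(\Ad)$ with respect to $\tau$.
\end{thm}

We shall see in Lemma~\ref{lem:pic} that the leading constant is the one predicted by Peyre. Since $\tau$ has full support, $X$ satisfies the Hasse principle and weak approximation, and by \cite[Proposition~3.3]{peyre} the equidistribution yields the conjecture for every adelic metric on the anticanonical bundle. We have not tried to optimise \eqref{cond}, and in the cases covered by \cite{BHB} and \cite{schindler} those papers require far fewer variables.

One cannot in general take $U=X$, even for hyperplane sections. Let $n$ be odd, and let $X\subset\Gr(2,n)$ parametrise the planes that are isotropic for an alternating form of rank $n-1$. This is a smooth hyperplane section with $a_1=n-1$. The planes through the kernel of the form make up a subvariety $\mathbb P^{n-2}\subset X$, which by itself contains $\gg B$ points of height at most $B$.

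Theorem~\ref{thm:manin} applies in particular to complete intersections in the Grassmannians of all classical groups, as isotropy is expressed by a section of the symmetric or exterior square of the dual tautological bundle.

\begin{cor}\label{cor:gr}
Let $k\ge2$. Let $Y_0$ be either $\Gr(k,n)$ or the variety of $k$-dimensional totally isotropic subspaces of a non-degenerate quadratic or alternating form on $\Q^n$. Then the Manin--Peyre conjecture holds for every smooth complete intersection in $Y_0$ of $t$ hypersurfaces over $\Q$ of degree at most $d$ in the Pl\"ucker coordinates, provided that
\[
 n\ge\big(6kd(t+k^2)\big)^{6k^2d}.
\]
\end{cor}

The closest earlier results concern the case in which every $k_\nu$ equals $1$. Schindler \cite{schindler} proves the conjecture for smooth hypersurfaces of bidegree $(d_1,d_2)$ in $\mathbb P^{n_1-1}\times\mathbb P^{n_2-1}$ when $d_1,d_2\ge2$ and $\min n_\nu>1+3\cdot2^{d_1+d_2}d_1d_2$. She also obtains an asymptotic formula for systems of forms that share one bidegree, and Hochfilzer \cite{hoch} has refined this for small bidegrees. For more factors there are results on hypersurfaces \cite{mignot} and on diagonal equations \cite{BB,KW}. Our theorem needs no such restrictions on the shape of the system.

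\begin{cor}\label{cor:multi}
The Manin--Peyre conjecture holds for every smooth complete intersection in $\mathbb P^{n_1-1}\times\dots\times\mathbb P^{n_\rho-1}$ of $r$ hypersurfaces over $\Q$ of total degree at most $D$, provided that $\min n_\nu\ge(6Dr)^{6D\rho}$. The multidegrees may differ from one another and may have zero entries.
\end{cor}

Peyre \cite[Question~4.8]{beyond} has proposed that one should prescribe all the heights $H_\nu$ at once. We prove a statement of this type in which the heights may grow at unrelated rates, and deduce Theorem~\ref{thm:manin} from it.

\begin{thm}\label{thm:all}
Under the hypotheses of Theorem~\ref{thm:manin} there is a dense open subset $U\subset X$ such that, for every continuous function $\varphi$ on $X(\Ad)$,
\[
 \sum_{\substack{x\in U(\Q)\\ H_\nu(x)\le T_\nu\ (1\le\nu\le\rho)}}\varphi(x)=\Big(\int\varphi\dd\tau+o(1)\Big)\prod_{\nu=1}^\rho\frac{T_\nu^{a_\nu}}{a_\nu}
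\]
as $\min T_\nu\to\infty$. For all $T_1,\dots,T_\rho\ge1$ the sum is $O(T_1^{a_1}\cdots T_\rho^{a_\rho})$.
\end{thm}

The difficulty is that a lattice of given determinant can have basis vectors of very different lengths. Skew lattices are not rare enough to be estimated trivially, so one has to solve $\B f=\B0$ in boxes of every shape. Weyl differencing in prescribed blocks of variables isolates the forms of one multidegree, and it has been carried out in unequal boxes by Schindler \cite{bihom} and Brandes \cite{FRF,definite}. The number of variables that this requires grows with the eccentricity of the box. Schindler \cite{schindler} overcomes this for two blocks by fixing the shorter one, and Brandes \cite{lines} counts pairs of points spanning a line on a hypersurface with no restriction on their relative sizes.

We too fix the short blocks, but we never average the local densities of the fibres. We only use that the normalised count on a fibre hardly changes when the long sides of the box are shortened. In this way the large gaps between the side lengths can be closed one at a time, until the eccentricity is bounded.

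\section{Setup}\label{sec:setup}

\textbf{Notation.} We write $e(x)=e^{2\pi ix}$, and $\|x\|$ is the distance from $x$ to the nearest integer. For a vector $\B x$ we let $|\B x|$ be the maximum norm, but for a multidegree $\mu$ we let $|\mu|$ be the sum of the entries. Variables come in blocks $\B x=(\B x_1,\dots,\B x_m)$, where $\B x_i$ has $s_i$ entries, and $s=s_1+\dots+s_m$. For $\B P=(P_1,\dots,P_m)$ we put $\B P^\mu=\prod_iP_i^{\mu_i}$, and the products $\B P\B x$ and $\B x/\B P$ are taken block by block. For a form $F$ we set $\sing F=\{\B x\in\C^s:\nabla F(\B x)=\B0\}$. The empty set has codimension $\infty$.

Two standard facts will be used repeatedly. First, codimension is subadditive under intersections of closed cones, and it does not increase when a cone is pulled back by a linear map. Secondly, a subset of $\C^s$ of codimension at least $c$, defined by polynomials of bounded degree, has
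\begin{equation}\label{trivial}
 O(VP^{-c})
\end{equation}
integer points in any box of volume $V$ whose sides are at least $P\ge1$. This follows from \cite[Theorem~3.1]{browning} on covering the box by cubes.\\

All our results derive from one counting theorem. Let $f_1,\dots,f_r$ be integral forms that are homogeneous in each block, with multidegrees $\mu_1,\dots,\mu_r$. Let $w\in C_c^\infty(\R^s)$, and let $\omega=\prod_p\omega_p$, where $\omega_p$ is a locally constant function on $\Z_p^s$ that equals $1$ for almost all $p$. Put
\begin{align*}
 \Pi(\B P)&=\prod_{i=1}^mP_i^{s_i}\prod_{l=1}^r\B P^{-\mu_l},\\
 \chi_\infty(w)&=\int_{\R^r}\int_{\R^s}w(\bxi)e(\bg\cdot\B f(\bxi))\dd\bxi\dd\bg,\\
 \chi_p(\omega_p)&=\lim_{j\to\infty}p^{jr}\int_{\bxi\in\Z_p^s,\ p^j\mid\B f(\bxi)}\omega_p(\bxi)\dd\bxi.
\end{align*}

\begin{thm}\label{thm:box}
Suppose that $1\le|\mu_l|\le D$ for all $l$, and that
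\[
 \codim\sing F\ge D(6Dr)^{5Dm}
\]
whenever $F$ is a non-trivial complex linear combination of forms $f_l$ with a common multidegree. Then there are $\delta>0$ and a Zariski closed set $Z$, defined over $\Q$ and of codimension greater than $r+m^2$, such that for all $w$, $\omega$ and all $P_1,\dots,P_m\ge1$ one has
\[
 \sum_{\substack{\B x\in\Z^s\setminus Z\\ \B f(\B x)=\B0}}w(\B x/\B P)\omega(\B x)=\Pi(\B P)\Big(\chi_\infty(w)\prod_p\chi_p(\omega_p)+O(P_{\min}^{-\delta})\Big).
\]
The implied constant depends on $\B f$, $w$ and $\omega$ only. The inner integral in $\chi_\infty(w)$ is an integrable function of $\bg$, and $\chi_p(1)=1+O(p^{-2})$.
\end{thm}

In the remainder of this section we deduce Theorems~\ref{thm:manin} and~\ref{thm:all}. The blocks are now the $m$ columns of $x_1,\dots,x_\rho$. After a change of basis, $\pi$ is diagonal on the diagonal torus of $G$ and $\B f$ has integer coefficients. Each $f_l$ is then multihomogeneous with $1\le|\mu_l|\le D$, and $\mu_1+\dots+\mu_r$ has the entry $c_\nu$ at each column of $x_\nu$. Hence
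\begin{equation}\label{Pi}
 \Pi(\B P)=\prod_{\nu=1}^\rho(P_{\nu,1}\cdots P_{\nu,k_\nu})^{a_\nu},
\end{equation}
where $P_{\nu,j}$ is the side belonging to the $j$-th column of $x_\nu$. Note that $c_\nu\le Dr$, so that $a_\nu>k_\nu$.

Let $W=\{\B f=\B0\}\subset M$ and $W^\circ=W\cap M^\circ$. If $F$ is a non-trivial combination of forms $f_l$ of one multidegree, then $W\cap\sing F$ lies in $M\setminus M^\circ$, which has codimension $\min(n_\nu-k_\nu+1)$. Thus \eqref{cond} gives
\[
 \codim\sing F\ge(6Dr)^{6Dm}-m-r\ge D(6Dr)^{5Dm},
\]
and Theorem~\ref{thm:box} applies. Since $\dim G\le m^2$, we have $\dim Z<\dim M-r-\dim G=\dim X$. We define $U$ to be the complement in $X$ of the closure of the image of $Z\cap W^\circ$.

Let $L_\nu$ be the restriction to $X$ of the Pl\"ucker class of the $\nu$-th factor.

\begin{lem}\label{lem:pic}
The variety $X$ is geometrically integral. The classes $L_1,\dots,L_\rho$ form a basis of its geometric Picard group and generate its effective cone, and $-K_X=\sum_\nu a_\nu L_\nu$.
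\end{lem}

\begin{proof}
We work over $\overline\Q$. Each component of the cone $W$ has codimension at most $r$ and so meets $M^\circ$. Hence $W$ is a complete intersection, and it is smooth outside a set of codimension at least $4$ in $W$. It is therefore normal and, being connected, integral. A complete intersection local ring that is regular in codimension $3$ is factorial \cite[XI, Corollaire~3.14]{SGA2}, and a normal graded domain has the same class group as its local ring at the vertex \cite[Corollary~10.3]{fossum}. So the coordinate ring of $W$ is factorial, and its units are constant.

A prime divisor on $X$ pulls back to a $G$-stable prime divisor on $W$. The equation of the latter is unique up to a scalar, so it transforms under a character $\prod_\nu(\det g_\nu)^{b_\nu}$, and $b_\nu\ge0$ because it is a polynomial. The divisor thus has class $\sum b_\nu L_\nu$. A relation between the $L_\nu$ would produce a non-constant unit on $W^\circ$, and hence on $W$. The last assertion is the adjunction formula.
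\end{proof}

It follows that $X$ is Fano, and that the factors in Peyre's constant are
\[
 \alpha(X)=\frac1{(\rho-1)!\,a_1\cdots a_\rho},\qquad\beta(X)=1,\qquad\tau=\tau_\infty\prod_p(1-p^{-1})^\rho\tau_p.
\]

We next compare the local measures $\tau_v$ with the Leray measure $\lambda_v$ on $W^\circ(\Q_v)$, which is induced by the form $\mathrm dx/\mathrm d\B f$. This is the usual passage to a torsor; compare \cite{salberger}. Let $h_v(x_\nu)$ be the norm of the vector of maximal minors of $x_\nu$, Euclidean if $v=\infty$ and the maximum norm otherwise. These norms define the metrics that give rise to the heights $H_\nu$. The Leray form is multiplied by $\prod_\nu(\det g_\nu)^{a_\nu}$ under $g\in G$, and dividing it by the invariant form $\prod_\nu(\det g_\nu)^{-k_\nu}\mathrm dg_\nu$ gives the adjunction isomorphism. Since $W^\circ\to X$ is Zariski locally trivial, Fubini's theorem shows that
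\begin{equation}\label{fubini}
 \int\phi(x)\prod_\nu h_v(x_\nu)^{-a_\nu}\dd\lambda_v(x)=\int_{X(\Q_v)}\int_{G(\Q_v)}\phi(xg)\dd g\dd\tau_v
\end{equation}
for measurable $\phi\ge0$, where $\mathrm dg$ is the Haar measure attached to the invariant form.

Let $\varphi_v$ be a continuous function on $Y(\Q_v)$, locally constant if $v$ is finite. For $x\in M(\Z_p)$ put $\omega_p(x)=\varphi_p(x)$ if $h_p(x_\nu)=1$ for all $\nu$, and $\omega_p(x)=0$ otherwise. As $\B f$ is a submersion along $W^\circ$, we have $\chi_p(\omega_p)=\int\omega_p\dd\lambda_p$. The group $\GL_k(\Z_p)$ has volume $\prod_{j\le k}(1-p^{-j})$, so \eqref{fubini} gives
\begin{equation}\label{padic}
 \chi_p(\omega_p)=\prod_{\nu=1}^\rho\prod_{j=1}^{k_\nu}(1-p^{-j})\int\varphi_p\dd\tau_p.
\end{equation}
Similarly, Fourier inversion gives $\chi_\infty(w)=\int w\dd\lambda_\infty$ when $w$ is supported in $M^\circ(\R)$. The group $G(\Z)$ acts freely and properly on $W^\circ(\R)$ and preserves $\lambda_\infty$. Let $\Omega$ be the part of the quotient on which $h_\infty(x_\nu)\le1$ for all $\nu$. By \cite{siegel} the volume of $\SL_k(\R)/\SL_k(\Z)$ is $\zeta(2)\cdots\zeta(k)$. Integrating $t^{a_\nu}\dd t/t$ over $0<t=|\det g_\nu|\le1$, we infer from \eqref{fubini} that
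\begin{equation}\label{real}
 \int_\Omega\varphi_\infty\dd\lambda_\infty=\prod_{\nu=1}^\rho\frac{\zeta(2)\cdots\zeta(k_\nu)}{a_\nu}\int\varphi_\infty\dd\tau_\infty.
\end{equation}

Let $\mathcal L(\B T)$ be the set of tuples $\Lambda=(\Lambda_1,\dots,\Lambda_\rho)$ of lattices $\Lambda_\nu\subset\Z^{n_\nu}$ of rank $k_\nu$ and determinant at most $T_\nu$ whose spans define a point of $U$. We do not require the lattices to be primitive. Write $\B T^{\B a}=\prod_\nu T_\nu^{a_\nu}$. The next lemma is where boxes of arbitrary shape are needed.

\begin{lem}\label{lem:cusp}
One has $\card\mathcal L(\B T)\ll\B T^{\B a}$. Moreover, if $K\ge1$, then only $O(K^{-1/2}\B T^{\B a})$ elements of $\mathcal L(\B T)$ contain a lattice $\Lambda_\nu$ with $\det\Lambda_\nu\le T_\nu/K$, or one whose last successive minimum exceeds $K$ times its first.
\end{lem}

\begin{proof}
Consider the tuples for which the $j$-th minimum of $\Lambda_\nu$ lies in $[P_{\nu,j},2P_{\nu,j})$, where the $P_{\nu,j}\ge1$ are powers of two. By Minkowski's second theorem $\prod_jP_{\nu,j}\asymp\det\Lambda_\nu$, and $\Lambda_\nu$ has a basis whose $j$-th vector has length $O(P_{\nu,j})$. Adding multiples of the first vector to the last, we obtain $\gg P_{\nu,k_\nu}/P_{\nu,1}$ such bases. Every choice of bases is an integer zero of $\B f$ outside $Z$. By Theorem~\ref{thm:box} and \eqref{Pi}, the number of tuples under consideration is therefore
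\[
 \ll\prod_{\nu=1}^\rho(P_{\nu,1}\cdots P_{\nu,k_\nu})^{a_\nu}\frac{P_{\nu,1}}{P_{\nu,k_\nu}}.
\]
For each $\nu$ there are $O((u+1)^{k_\nu})$ choices of the $P_{\nu,j}$ with a given product and with $P_{\nu,k_\nu}/P_{\nu,1}=2^u$. Both assertions follow on summing over $u$ and over the product.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
The upper bound is contained in Lemma~\ref{lem:cusp}. By this bound and the Stone--Weierstrass theorem we may assume that $\varphi=\prod_v\varphi_v$, where the $\varphi_v$ are as above, take values in $[0,1]$, and equal $1$ at all primes beyond some $p_0$. Fix $p_1>p_0$ and put $\omega=\prod_{p\le p_1}\omega_p$. The corresponding Euler product in Theorem~\ref{thm:box} is
\begin{equation}\label{euler}
 \F S=(1+O(p_1^{-1}))\prod_{p\le p_1}\chi_p(\omega_p).
\end{equation}

Take $P_{\nu,j}=T_\nu^{1/k_\nu}$, and place the mass $\omega(x)\B T^{-\B a}$ at $x/\B P$ for each integer point $x\in W^\circ\setminus Z$. By Theorem~\ref{thm:box}, these measures converge vaguely to $\F S\lambda_\infty$ on $W^\circ(\R)$ as $\min T_\nu\to\infty$. The preimage of $X\setminus U$ is closed and $\lambda_\infty$-null, is stable under our scaling, and contains $Z\cap W^\circ$. The convergence therefore persists if we keep only the points $x$ above $U$. The measures are then $G(\Z)$-invariant, and they converge vaguely on the quotient by $G(\Z)$.

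The tuples that are not counted in the second part of Lemma~\ref{lem:cusp} have, after scaling, bases in a compact subset of $W^\circ(\R)$ that depends only on $K$. So no mass escapes from $\Omega$. As the boundary of $\Omega$ is null, we obtain
\begin{equation}\label{lattices}
 \B T^{-\B a}\sum_{\Lambda\in\mathcal L(\B T)}\omega(\Lambda)\varphi_\infty(\Lambda)\longrightarrow\F S\int_\Omega\varphi_\infty\dd\lambda_\infty.
\end{equation}

The tuples of primitive lattices contribute to \eqref{lattices} precisely the sum in the theorem. In any other tuple with $\omega(\Lambda)\ne0$, some $\Lambda_\nu$ has prime index $p>p_1$ in another sublattice of $\Z^{n_\nu}$. A lattice of rank $k_\nu$ has at most $2p^{k_\nu-1}$ sublattices of index $p$. By Lemma~\ref{lem:cusp}, the number of these tuples is
\[
 \ll\B T^{\B a}\sum_\nu\sum_{p>p_1}p^{k_\nu-1-a_\nu}\ll\B T^{\B a}/p_1.
\]
We now insert \eqref{padic}, \eqref{real} and \eqref{euler} into \eqref{lattices} and let $p_1\to\infty$. The zeta values cancel against the factors with $j\ge2$ in \eqref{padic}, and the limit is $(a_1\cdots a_\rho)^{-1}\int\varphi\dd\tau$.
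\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:manin}]
In view of Lemma~\ref{lem:pic} and Theorem~\ref{thm:all} we may suppose that $\rho\ge2$. Let $\varphi\ge0$ be continuous, put $c=(a_1\cdots a_\rho)^{-1}\int\varphi\dd\tau$, and place the mass $\varphi(x)$ at $\B u=(H_\nu(x)^{a_\nu})_\nu$ for each $x\in U(\Q)$. Fix a small $\eta>0$, and consider the cells
\[
 \exp(\eta(j_\nu-1))<u_\nu\le\exp(\eta j_\nu)\qquad(j_1,\dots,j_\rho\ge0).
\]
By Theorem~\ref{thm:all} and inclusion-exclusion, there is $J=J(\eta)$ such that every cell with $\min j_\nu\ge J$ has mass $c+O(\eta)$ times its volume. The remaining cells that meet the region $u_1\cdots u_\rho\le B$ have total mass and volume $O_\eta(B(\log B)^{\rho-2})$, by the upper bound in the same theorem. The product $u_1\cdots u_\rho$ varies by a factor $1+O(\eta)$ on each cell, and the part of $[1,\infty)^\rho$ on which it is at most $B$ has volume $\sim B(\log B)^{\rho-1}/(\rho-1)!$. Letting first $B\to\infty$ and then $\eta\to0$, we find that
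\[
 \sum_{x\in U(\Q),\ H(x)\le B}\varphi(x)=(c+o(1))\frac{B(\log B)^{\rho-1}}{(\rho-1)!}.
\]
This gives both the asymptotic formula and the equidistribution.
\end{proof}

Corollary~\ref{cor:gr} is the case $\rho=1$, $m=k$, $D\le kd$, $r\le t+k^2$, and Corollary~\ref{cor:multi} is the case $k_1=\dots=k_\rho=1$. It remains to prove Theorem~\ref{thm:box}.

\section{The Weyl inequality}\label{sec:weyl}

We begin by describing the non-degeneracy that the differencing argument requires. Let $F$ be a form of multidegree $\mu$, with $|\mu|=d\ge1$. Choose a sequence $i_1,\dots,i_d$ in which each $i$ occurs $\mu_i$ times, and define the multilinear form
\[
 \Gamma_F(\B h_1,\dots,\B h_d)=\partial_{\B h_1}\cdots\partial_{\B h_d}F,
\]
where $\B h_j$ is a vector in the block $i_j$. We write $\B h=(\B h_1,\dots,\B h_{d-1})$ and put
\[
 \rank F=\codim\{\B h:\Gamma_F(\B h,\cdot)=0\}.
\]
This is the geometric rank of \cite{KMZ}. It does not depend on the order of the $i_j$. Indeed, viewing $\Gamma_F$ as a matrix in its last two arguments, we see that $\rank F$ is the minimum over $t$ of the sum of $t$ and the codimension of the locus where this matrix has rank $t$, and this description is unchanged by transposition. A non-zero linear form has rank $\infty$, and the zero form has rank $0$. The \emph{rank of a system} is the least rank of a non-trivial complex linear combination of its members of a common multidegree.

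\begin{lem}\label{lem:rank}
If $1\le d\le D$, then $\codim\sing F\le D\rank F$.
\end{lem}

\begin{proof}
The case $d=1$ is trivial, so let $d\ge2$. Suppose that $\mu_i\ge1$, and take $i_d=i$. The locus where the gradient of $F$ in the block $i$ vanishes is the preimage of the cone $\{\Gamma_F(\B h,\cdot)=0\}$ under the linear map $\B x\mapsto(\B x_{i_1},\dots,\B x_{i_{d-1}})$. Its codimension is thus at most $\rank F$, and $\sing F$ is the intersection of at most $D$ such cones.
\end{proof}

We fix the constants
\begin{gather*}
 b=Dr+1,\qquad E=7Dr^2(3D)^D,\qquad A=(4DE)^{m-1},\\
 \kappa=8ADEr,\qquad\sigma=2^{D-1}\kappa+r.
\end{gather*}
Since $4DE\le(6Dr)^{D+2}$, we have $4^Dm\kappa\le(6Dr)^{5Dm}$. By Lemma~\ref{lem:rank}, the system in Theorem~\ref{thm:box} therefore satisfies
\begin{equation}\label{rankf}
 \rank\B f\ge4^Dm\kappa.
\end{equation}

Our estimates will be applied to the fibres of $\B f$, so they have to be uniform. We consider a system $\B g$ of at most $r$ integral forms $g_l$ in at most $m$ blocks, of multidegrees $\mu_l$ with $1\le|\mu_l|\le D$, and we assume that
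\[
 \rank\B g\ge\sigma.
\]
The weight $w$ ranges over a bounded subset of $C_c^\infty(\R^s)$, by which we mean that its support and its derivatives of each order are uniformly bounded. The function $\omega$ is uniformly bounded and has a fixed period $q_0$. Implied constants may depend on these data and on $s,m,r,D$, but not on the coefficients of $\B g$. Instead, $R$ will always denote an upper bound for the absolute values of these coefficients, and we assume that $R$ exceeds a sufficiently large constant.

The first step is a form of Birch's argument \cite{birch} with short differences.

\begin{lem}\label{lem:short}
Let $L\ge R$, and let $u$ range over a bounded subset of $C_c^\infty(\R^s)$. Let $\Phi$ be a real polynomial of degree at most $d$ whose part of degree $d$ is $\sum_{|\mu_l|=d}\vartheta_lg_l$. Then at least one of the following holds.
\begin{enumerate}[(A)]
\item One has $\sum_{\B v\in\Z^s}u(\B v/L)e(\Phi(\B v))\ll L^sR^{-\kappa}$.
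\item For each $l$ with $|\mu_l|=d$ there are integers $a$ and $1\le q\le R^b$ with $|q\vartheta_l-a|\le R^b/L$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that (B) fails for a form of multidegree $\mu$. Choose $i_1,\dots,i_d$ for $\mu$ as above, and put $\Gamma=\sum_{\mu_l=\mu}\vartheta_l\Gamma_{g_l}$. Let $T$ be the sum in (A), divided by $L^s$. We apply van der Corput's inequality $d-1$ times, the $j$-th time with shifts $\B h_j$ in the block $i_j$ of size at most $R$. Together with Cauchy's inequality this gives
\[
 |T|^{2^{d-1}}\ll\prod_{j<d}R^{-s_{i_j}}\sum_{|\B h|\le R}|T_{\B h}|,\qquad T_{\B h}=L^{-s}\sum_{\B v}u_{\B h}(\B v/L)e(\Phi_{\B h}(\B v)).
\]
Here $u_{\B h}$ is a product of translates of $u$ and $\overline u$, and so again lies in a bounded subset of $C_c^\infty(\R^s)$. The iterated difference $\Phi_{\B h}$ has degree at most $1$, and the coefficient of the $n$-th variable of the block $i_d$ is $\Gamma(\B h,\B e_n)$, since the forms of all other multidegrees are annihilated by $\partial_{\B h_1}\cdots\partial_{\B h_d}$. Repeated summation by parts yields
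\begin{equation}\label{parts}
 T_{\B h}\ll\big(1+L\max_n\|\Gamma(\B h,\B e_n)\|\big)^{-\sigma}.
\end{equation}

Let $\mathcal V$ be the set of $\B h$ for which the linear forms $\Gamma_{g_l}(\B h,\cdot)$ with $\mu_l=\mu$ are dependent. It is a union of sets of codimension at least $\sigma$, parametrised by a projective space of dimension less than $r$. By \eqref{trivial} it contains a proportion $O(R^{r-\sigma})$ of our $\B h$.

If $\B h\notin\mathcal V$, then the integer matrix $(\Gamma_{g_l}(\B h,\B e_n))_{l,n}$ has independent rows, and its entries are $O(R^D)$. Suppose that $\|\Gamma(\B h,\B e_n)\|\le R/L$ for all $n$, and let $q$ be the absolute value of a non-zero maximal minor. Then $q\ll R^{Dr}$, and Cramer's rule gives $\|q\vartheta_l\|\ll R^{Dr}/L$ for all $l$ with $\mu_l=\mu$. As $R$ is large, this contradicts the failure of (B). Hence $T_{\B h}\ll R^{-\sigma}$ by \eqref{parts}. Altogether $|T|^{2^{d-1}}\ll R^{r-\sigma}=R^{-2^{D-1}\kappa}$, which gives (A).
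\end{proof}

Now put $P=P_{\min}$ and $V=\prod_iP_i^{s_i}$, and define
\[
 S(\ba)=\sum_{\B x\in\Z^s}w(\B x/\B P)\omega(\B x)e(\ba\cdot\B g(\B x)).
\]
Let $\F M(Q)$ be the set of $\ba$ modulo $1$ for which there are integers $1\le q\le Q$ and $a_l$ with
\[
 |\alpha_l-a_l/q|\le Q\B P^{-\mu_l}\quad\text{for all }l.
\]

We treat the degrees in decreasing order, as in \cite{schmidt85} and \cite{BHB}. The approximations in Lemma~\ref{lem:short} are weak, but they can be sharpened by applying the lemma along progressions with varying common differences. This takes the place of Davenport's shrinking lemma.

\begin{lem}\label{lem:weyl}
Suppose that $R^E\le P$. Then for every $\ba$ at least one of the following holds.
\begin{enumerate}[(A)]
\item One has $S(\ba)\ll VR^{-\kappa}$.
\item The point $\ba$ lies in $\F M(R^E)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\Theta_D=R^{7Dr^2}$ and $\Theta_{d-1}=\Theta_d^{3D}$, so that $\Theta_0=R^E$. Assuming that (A) fails for a sufficiently large implied constant, we show for $d=D,\dots,0$ that there is a multiple $q\le\Theta_d$ of $q_0$ with
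\begin{equation}\label{induct}
 \alpha_l=a_l/q+\beta_l,\qquad|\beta_l|\le\Theta_d\B P^{-\mu_l}\qquad(|\mu_l|>d).
\end{equation}
For $d=D$ we take $q=q_0$, and the case $d=0$ is (B).

Suppose that \eqref{induct} holds for some $d\ge1$. Write $\Theta=\Theta_d$ and $L=R^{2b+1}$, and note that $2RL\le\Theta$ and $\Theta^3\le P$. Let $\B t=(t_i)$ be any tuple of powers of two with
\begin{equation}\label{trange}
 1\le t_i\le P_i/(\Theta^2RL).
\end{equation}
Fix a non-zero smooth function $\psi\ge0$ supported in $[-1,1]^s$, and denote the summand of $S(\ba)$ by $\phi(\B x)$. Then
\[
 S(\ba)\sum_{\B v}\psi(\B v/L)=\sum_{\B z}\sum_{\B v}\psi(\B v/L)\phi(\B z+q\B t\B v),
\]
and only $O(V)$ values of $\B z$ contribute.

On the progression $\B x=\B z+q\B t\B v$, both $\omega(\B x)$ and the factors $e(a_lg_l(\B x)/q)$ with $|\mu_l|>d$ are constant. The function
\[
 w_1(\bxi)=w(\bxi)e\Big(\sum_{|\mu_l|>d}\beta_l\B P^{\mu_l}g_l(\bxi)\Big)
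\]
has $j$-th derivatives $O((\Theta R)^j)$, while $qLt_i/P_i\le(\Theta R)^{-1}$. So the functions $u(\bxi)=\psi(\bxi)w_1((\B z+qL\B t\bxi)/\B P)$ lie in a bounded subset of $C_c^\infty(\R^s)$. Up to a bounded factor, the inner sum is therefore of the type considered in Lemma~\ref{lem:short}, with
\[
 \Phi(\B v)=\sum_{|\mu_l|\le d}\alpha_lg_l(\B z+q\B t\B v),\qquad\vartheta_l=q^d\B t^{\mu_l}\alpha_l.
\]
The $\vartheta_l$ do not depend on $\B z$. Since (A) fails, we conclude that for every $\B t$ and every $l$ with $|\mu_l|=d$ there is a fraction $a_{\B t}/q_{\B t}$ with
\begin{equation}\label{approx}
 1\le q_{\B t}\le R^b,\qquad\Big|q^d\B t^{\mu_l}\alpha_l-\frac{a_{\B t}}{q_{\B t}}\Big|\le\frac{R^b}{q_{\B t}L}.
\end{equation}

Fix $l$, and suppose that $\B t'$ arises from $\B t$ by doubling one entry. Then $\B t'^{\mu_l}=c\,\B t^{\mu_l}$ with an integer $c\le2^D$, and \eqref{approx} gives
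\[
 \Big|\frac{a_{\B t'}}{q_{\B t'}}-c\,\frac{a_{\B t}}{q_{\B t}}\Big|\le\frac{(2^D+1)R^{2b}}{q_{\B t}q_{\B t'}L}<\frac1{q_{\B t}q_{\B t'}}.
\]
The left hand side therefore vanishes. It follows that $a_{\B t}/q_{\B t}=\B t^{\mu_l}a_{\B 1}/q_{\B 1}$ throughout the range \eqref{trange}, where $\B1=(1,\dots,1)$. Taking each $t_i$ as large as possible in \eqref{approx}, we find that
\[
 \Big|\alpha_l-\frac{a_{\B 1}}{q^dq_{\B 1}}\Big|\le\B t^{-\mu_l}\le(2\Theta^2RL)^d\B P^{-\mu_l}\le\Theta^{3D}\B P^{-\mu_l}.
\]
As the new denominator we take the product of $q^d$ and the numbers $q_{\B 1}$ for all $l$ with $|\mu_l|=d$. It is a multiple of $q$, and it is at most $\Theta^DR^{br}\le\Theta^{3D}$. This establishes \eqref{induct} for $d-1$.
\end{proof}

\section{Implementation of the circle method}

We keep the conventions of Section~\ref{sec:weyl}, and first treat boxes of bounded eccentricity. Put
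\begin{align*}
 S_q(\B a)&=(qq_0)^{-s}\sum_{\B x\bmod qq_0}\omega(\B x)e(\B a\cdot\B g(\B x)/q),\\
 v(\bg)&=\int_{\R^s}w(\bxi)e(\bg\cdot\B g(\bxi))\dd\bxi,
\end{align*}
and
\[
 \F S(Q)=\sum_{q\le Q}\sum_{\substack{\B a\bmod q\\(\B a,q)=1}}S_q(\B a),\qquad\F J(Q)=\int_{|\bg|\le Q}v(\bg)\dd\bg.
\]
None of these quantities depends on $\B P$. We write $\Pi_{\B g}(\B P)=V\prod_l\B P^{-\mu_l}$.

\begin{lem}\label{lem:bounded}
Suppose that $R^{4E}\le P$ and $P_{\max}\le P^A$. Let $Z'$ be a set of codimension at least $\kappa$ that is defined by polynomials of bounded degree. Then
\[
 \sum_{\substack{\B x\in\Z^s\setminus Z'\\ \B g(\B x)=\B0}}w(\B x/\B P)\omega(\B x)=\Pi_{\B g}(\B P)\big(\F S(R^E)\F J(R^E)+O(R^{-r-1})\big).
\]
\end{lem}

\begin{proof}
We have $\Pi_{\B g}(\B P)\ge VP^{-ADr}$ and $R^{r+1}\le P$, so any error $O(VP^{-ADr-1})$ is acceptable. By \eqref{trivial} we may thus ignore $Z'$, and the sum becomes the integral of $S(\ba)$ over the torus.

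Let $R_j=2^jR$, and let $J$ be the largest index with $R_J^E\le P$. Outside $\F M(R_J^E)$, Lemma~\ref{lem:weyl} gives $S(\ba)\ll VP^{-\kappa/E}=VP^{-8ADr}$, which is acceptable. The set $\F M(Q)$ has measure $O(Q^{2r+1}\Pi_{\B g}(\B P)/V)$. Hence, by Lemma~\ref{lem:weyl} again, the sets $\F M(R_{j+1}^E)\setminus\F M(R_j^E)$ with $0\le j<J$ contribute
\[
 \ll\Pi_{\B g}(\B P)\sum_{j\ge0}R_j^{E(2r+1)-\kappa}\ll\Pi_{\B g}(\B P)R^{-r-1}.
\]

It remains to consider $\F M(Q)$ with $Q=R^E\le P^{1/4}$. Since $2Q^3<P$, the boxes around distinct points $\B a/q$ are disjoint. Write $\alpha_l=a_l/q+\gamma_l\B P^{-\mu_l}$ with $|\bg|\le Q$, and apply Poisson summation in each residue class modulo $qq_0$. The $j$-th derivatives of $w(\bxi)e(\bg\cdot\B g(\bxi))$ are $O((QR)^j)=O(P^{j/2})$, whereas the non-zero frequencies are $\gg P^{3/4}$. Thus for every fixed $C>0$ we have
\begin{equation}\label{major}
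 S(\ba)=VS_q(\B a)v(\bg)+O(VP^{-C}).
\end{equation}
Integration over $\F M(Q)$ now gives the main term. If $\B g$ is the empty system, then the lemma is simply \eqref{major} with $q=1$.
\end{proof}

For the system $\B f$ itself we need to complete the singular series and the singular integral.

\begin{lem}\label{lem:conv}
Let $\B g=\B f$, and let $w$ and $\omega$ be fixed as in Theorem~\ref{thm:box}. Then $S_q(\B a)\ll q^{-8r}$ when $(\B a,q)=1$, and $v(\bg)\ll(1+|\bg|)^{-8r}$. Moreover $\chi_p(1)=1+O(p^{-2})$, and
\[
 \F S(Q)\F J(Q)=\chi_\infty(w)\prod_p\chi_p(\omega_p)+O(Q^{-1}).
\]
\end{lem}

\begin{proof}
Take all sides equal to $P$, and let $P\to\infty$ with everything else fixed. To bound $S_q(\B a)$ we may assume that $q$ is large and that $\int w=1$. With $R=(q/2)^{1/E}$, the point $\B a/q$ eventually lies outside $\F M(R^E)$. Since $S(\B a/q)/V\to S_q(\B a)$, Lemma~\ref{lem:weyl} gives $S_q(\B a)\ll q^{-\kappa/E}\le q^{-8r}$.

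To bound $v(\bg)$ we may assume that $|\bg|$ is large and that $\omega=1$. With $R=(|\bg|/2)^{1/E}$, the point $\ba=(\gamma_lP^{-|\mu_l|})_l$ eventually lies outside $\F M(R^E)$. Since $S(\ba)/V\to v(\bg)$, we get $v(\bg)\ll|\bg|^{-8r}$.

The series and the integral therefore converge absolutely, with tails $O(Q^{-1})$. By the Chinese remainder theorem the series is an Euler product, and by orthogonality its factor at $p$ is $\chi_p(\omega_p)$. Taking $\omega=1$, we obtain $\chi_p(1)=1+O(p^{-7r})$.
\end{proof}

We now construct the exceptional set. For a proper subset $I$ of $\{1,\dots,m\}$, let $\C^I$ denote the product of the blocks indexed by $I$. For $\B y\in\C^I$, let $\B f_{\B y}$ be the system of those forms $f_l(\B y,\cdot)$ for which $\mu_l$ has a non-zero entry outside $I$. We regard it as a system in the remaining blocks, with the restricted multidegrees. The fibre of a set $Z$ over $\B y$ is written $Z_{\B y}$.

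\begin{lem}\label{lem:Z}
There is a closed set $Z\subset\C^s$, defined over $\Q$ and of codimension at least $\kappa$, with the following property. For every proper subset $I$ and every $\B y\in\C^I$, either $Z_{\B y}$ is the whole fibre, or else
\[
 \rank\B f_{\B y}\ge\sigma\qquad\text{and}\qquad\codim Z_{\B y}\ge\kappa.
\]
\end{lem}

\begin{proof}
We start with an observation. Suppose that the zero set of a polynomial map $\Psi$ has codimension $c$, and let $\B v$ range over a linear subspace of its domain. Then
\begin{equation}\label{tangent}
 \codim\{(\bxi,\B v):\partial_{\B v}\Psi(\bxi)=\B0\}\le2c.
\end{equation}
Indeed, this set contains all pairs in which $\bxi$ is a smooth point of a largest component of the zero set and $\B v$ is tangent to that component at $\bxi$.

Fix $I$, and consider a non-trivial combination $F=\sum_lb_lf_l$ of forms whose multidegrees have the same non-zero restriction to the complement of $I$. Let $\Gamma(\B y;\cdot)$ be the multilinear form attached to $F(\B y,\cdot)$, and let
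\[
 \mathcal V_{\B b}=\{(\B y,\B h):\Gamma(\B y;\B h,\cdot)=0\}.
\]
Among the $\mu_l$ with $b_l\ne0$ choose one, say $\mu$, of largest total degree. Differentiate $\Gamma$ successively in new directions, $\mu_i$ times in the block $i$ for each $i\in I$. This takes at most $D-1$ steps. The result is independent of $\B y$, and it is the multilinear form attached to $\sum_{\mu_l=\mu}b_lf_l$. Applying \eqref{tangent} at each step, we infer from \eqref{rankf} that
\[
 \codim\mathcal V_{\B b}\ge2^{1-D}\rank\B f\ge2^{D+1}m\kappa.
\]

Let $\mathcal B_I$ be the set of $\B y$ with $\rank\B f_{\B y}<\sigma$. If $\B y\in\mathcal B_I$, then some $\mathcal V_{\B b}$ has a fibre of codimension less than $\sigma$ over $\B y$. Since $\B b$ ranges over finitely many projective spaces of dimension less than $r$, the set $\mathcal B_I$ is constructible and satisfies
\[
 \codim\mathcal B_I\ge2^{D+1}m\kappa-\sigma-r\ge2m\kappa.
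\]

Next we define $Z_I\subset\C^I$ by downward induction on $\card I$. It is the Zariski closure of the union of $\mathcal B_I$ with the set of all $\B y$ such that $\codim(Z_J)_{\B y}<\kappa$ for some proper subset $J\supsetneq I$. The points of the latter kind that arise from a given $J$ form a set of codimension at least $\codim Z_J-\kappa$. By induction it follows that $\codim Z_I\ge(m+\card I)\kappa$. Let $Z$ be the union of the preimages in $\C^s$ of all the $Z_I$. It is defined over $\Q$ and has codimension at least $\kappa$.

Suppose finally that $\B y\in\C^I$ and that $Z_{\B y}$ is not the whole fibre. Then for each $J\subset I$ the projection $\B y_J$ lies outside $Z_J$, and in particular $\B y\notin\mathcal B_I$. If on the other hand $J\not\subset I$, then the contribution of $Z_J$ to $Z_{\B y}$ is the product of an affine space and the fibre of $Z_J$ over $\B y_{I\cap J}$. This has codimension at least $\kappa$, because $\B y_{I\cap J}\notin Z_{I\cap J}$.
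\end{proof}

Since $\kappa>r+m^2$, the set $Z$ has the codimension claimed in Theorem~\ref{thm:box}. Let $\mathcal N(\B P)$ denote the sum in that theorem, divided by $\Pi(\B P)$. By symmetry we may assume that $P_1\le\dots\le P_m$. We say that $\B P$ has a \emph{gap} at $j$ if $P_{j+1}>P_j^{4DE}$. The next lemma shows that the last gap can be closed at little cost.

\begin{lem}\label{lem:gap}
Suppose that $P_1$ is sufficiently large, and let $j$ be the largest index at which $\B P$ has a gap. Let $\B P'$ be obtained from $\B P$ by replacing each of $P_{j+1},\dots,P_m$ by $P_j^{4DE}$. Then
\[
 \mathcal N(\B P)=\mathcal N(\B P')+O(P_1^{-1}).
\]
\end{lem}

\begin{proof}
Let $I=\{1,\dots,j\}$ and $\B x=(\B y,\B z)$ with $\B y\in\C^I$. The sum in Theorem~\ref{thm:box} involves $O(\prod_{i\le j}P_i^{s_i})$ values of $\B y$. We may restrict to those that satisfy the equations not involving $\B z$ and for which $Z_{\B y}$ is not the whole fibre.

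For such $\B y$ we apply Lemma~\ref{lem:bounded} to the sum over $\B z$, with $\B g=\B f_{\B y}$, $Z'=Z_{\B y}$ and $R=P_j^D$. The coefficients of $\B f_{\B y}$ are $O(P_j^{D-1})$, and hence at most $R$. The conditions on the rank and on $Z'$ hold by Lemma~\ref{lem:Z}, and the weights $w(\B y_1/P_1,\dots,\B y_j/P_j,\cdot)$ lie in a bounded set. Finally, $P_{j+1}\ge R^{4E}$, and $P_m\le P_{j+1}^A$ since there are no later gaps.

Write $\F S_{\B y}$ and $\F J_{\B y}$ for the truncated series and integral of the fibre. We have $\Pi(\B P)=\Pi_I\Pi_{\B g}(P_{j+1},\dots,P_m)$, where $\Pi_I$ depends only on $P_1,\dots,P_j$ and satisfies
\[
 \Pi_I\ge P_j^{-Dr}\prod_{i\le j}P_i^{s_i}.
\]
Summing over $\B y$, we therefore obtain
\[
 \mathcal N(\B P)=\Pi_I^{-1}\sum_{\B y}\F S_{\B y}(R^E)\F J_{\B y}(R^E)+O(P_j^{Dr}R^{-r-1}).
\]
The error is $O(P_j^{-D})$, and the main term does not depend on $P_{j+1},\dots,P_m$. The same argument applies to $\B P'$ and gives the same main term.
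\end{proof}

We can now complete the proof of Theorem~\ref{thm:box}. Suppose first that $P_1$ is large. The tuple $\B P'$ in Lemma~\ref{lem:gap} has no gap at $j$ or beyond. After at most $m-1$ applications of that lemma we thus arrive at a tuple $\B P^*$ without gaps, with $P_1^*=P_1$ and
\[
 \mathcal N(\B P)=\mathcal N(\B P^*)+O(P_1^{-1}).
\]
As $P_m^*\le P_1^A$, Lemma~\ref{lem:bounded} applies to $\B P^*$ with $\B g=\B f$, $Z'=Z$ and $R=P_1^{1/(4E)}$. Together with Lemma~\ref{lem:conv} it gives
\[
 \mathcal N(\B P)=\chi_\infty(w)\prod_p\chi_p(\omega_p)+O\big(P_1^{-1/(4E)}\big).
\]
If $P_1$ is bounded, then the theorem merely asserts that $\mathcal N(\B P)\ll1$. This follows from the case just treated on multiplying $\B P$ by a large constant, taking $\omega=1$, and replacing $w$ by a non-negative weight that equals $1$ on a ball about the origin containing the support of $w$. Theorem~\ref{thm:box} therefore holds with $\delta=1/(4E)$.

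\end{document}
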